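\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
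\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathscr F}
\newcommand{\PP}{\mathscr P}
\newcommand{\Eins}{\mathbf 1}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}

\title{On equations for local Galois deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give explicit equations for the versal deformation ring of a mod $p$ representation of the absolute Galois group of a $p$-adic field, over a large enough ring of coefficients. The prime, the field, the dimension and the representation are arbitrary. The equations come from a description of the completed group algebra by a quiver with relations, each of which equates a Demu\v{s}kin word with a multiplicative moment map.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $F$ be an extension of $\Qp$ of finite degree $n$ and let $G$ be its absolute Galois group. Our coefficients are the integers $\OO$ of another $p$-adic field $L$, with uniformizer $\varpi$ and residue field $k$. We write $\varepsilon$ for the cyclotomic character and $\omega$ for its reduction. A continuous representation $\rho:G\to\GL_d(k)$ has a versal deformation ring $R^{\ver}$, and obstruction theory says that this ring can be defined by $\dim H^2(G,\ad\rho)$ equations in $\dim H^1(G,\ad\rho)$ variables. Our aim is to write the equations down.

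Pa\v{s}k\=unas \cite{pas} does this for $F=\Qp$ and $\rho=\chi_1\oplus\chi_2$, where $\chi_1\chi_2^{-1}\neq\Eins,\omega^{\pm1}$. He determines the Cayley--Hamilton algebra and deduces that $R^{\ver}\cong R^{\mathrm{ps}}[[x,y]]/(xy-c)$, with $R^{\mathrm{ps}}$ the pseudo-deformation ring. For $p=2$ this reads
\begin{equation}\label{pasring}
R^{\ver}\cong\OO[\mu_2][[z_1,\dots,z_5,x,y]]/(z_5^2+2z_5-xy).
\end{equation}
We remove the hypotheses on $F$, on $d$ and on $\rho$. As in \cite{pas}, we first compute a non-commutative algebra which acts on all the deformations.

The answer is easiest to state when $\mu_p\subset F$, which is automatic for $p=2$, and $\rho=\bigoplus_i\chi_i^{\oplus\nu_i}$ with distinct characters $\chi_i$. Let $r(x_1,\dots,x_{n+2})$ be the Demu\v{s}kin relation of the maximal pro-$p$ quotient of $G$; for $F=\mathbb Q_2$ it is $x_1^2x_2^4[x_2,x_3]$. Take $n+2$ generic $\nu_i\times\nu_i$ matrices $X_{i,s}$ for each $i$, and $n$ generic $\nu_i\times\nu_j$ matrices $a_{ij,s}$ for each $i\neq j$. Then $R^{\ver}$ is the power series ring in their entries modulo the equations
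\begin{equation}\label{characters}
r(1+X_{i,1},\dots,1+X_{i,n+2})=\prod_{j>i,\ s}(1+a_{ij,s}a_{ji,s})\prod_{j<i,\ s}(1+a_{ij,s}a_{ji,s})^{-1}.
\end{equation}

In general, let $S$ be a finite set of absolutely irreducible $k$-representations of $G$ which is stable under $\sigma\mapsto\sigma(1):=\sigma\otimes\omega$. Let $A$ be the largest quotient of $\OO[[G]]$ whose simple modules lie in $S$. Let $T$ be the completed path algebra over $\OO$ of the quiver with vertex set $S$ and $\dim\Ext^1_G(\sigma,\tau)$ arrows from $\sigma$ to $\tau$. In \S\ref{notation} we attach to each orbit $i$ of twisting by $\omega$ on $S$ a relation
\begin{equation}\label{therelation}
\pr\bigl(r_i(x_{i,1},\dots,x_{i,g_i})\bigr)=\pr\Bigl(\prod_a(1+aa^*)^{c(a)}\Bigr)
\end{equation}
in $T$. Here $r_i$ is the Demu\v{s}kin relation of an explicit tame extension of $F$, the $x_{i,s}$ are Artin--Hasse exponentials of sums of arrows, $a$ and $a^*$ are sums of the remaining arrows, and each $c(a)$ is a value of $\varepsilon$ up to sign. The operator $\pr$ is a non-abelian projection onto the $\omega$-eigenspace. It is the identity if $\mu_p\subset F$.

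\begin{thm}\label{main}
After replacing $L$ by a finite unramified extension, $A$ is Morita equivalent to the quotient of $T$ by the relations \eqref{therelation}. The versal deformation ring of $\rho=\bigoplus_{\sigma\in S}\sigma^{\oplus\nu_\sigma}$ is obtained by substituting in \eqref{therelation} a generic $\nu_\tau\times\nu_\sigma$ matrix for each arrow $\sigma\to\tau$. This presentation has $\dim H^1(G,\ad\rho)$ variables and $\dim H^2(G,\ad\rho)$ equations.
\end{thm}

This is proved in Theorems \ref{algebra} and \ref{versal}. If $\rho$ is not semi-simple, then the same equations, expanded about a nilpotent solution, give its versal ring up to formal variables. In \S\ref{quadrics} we show that if $\rho$ is semi-simple and its constituents contain no full orbit, for instance if $d<[F(\mu_p):F]$, then the equations can be made homogeneous of degree two.

Equations were known in several cases besides \cite{pas}. Two-dimensional representations were studied by B\"ockle \cite{boe,boe3}, B\"ockle--Juschka \cite{bj} and Hu--Tan \cite{ht} by means of Demu\v{s}kin groups with operators; see \cite{jnw,dowd} for recent computations of this kind over $\Qp$. For trivial $\rho$ the equation is the Demu\v{s}kin relation itself, as in \cite{cdp,iy}. Any presentation of $G$, such as that of Jannsen--Wingberg \cite{jw} for odd $p$, gives equations for the framed deformation ring, but these are far from minimal and are not adapted to the constituents of $\rho$. For arbitrary $\rho$, B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{bip} prove that the deformation ring is a complete intersection and find its components, without computing equations. The closest general statement is due to Wang-Erickson \cite{we}, who presents the completed group algebra over $k$ by a quiver whose relations are the $A_\infty$-products on Galois cohomology. In general the higher products cannot be discarded, see P\'al--Quick \cite{pq}. Theorem \ref{main} evaluates these relations to all orders, and over $\OO$.

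The proof goes as follows. Let $D$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\mu_p)$. We show that $A$ is a crossed product of $D$ with a completed tensor algebra. We lift Demu\v{s}kin generators of open subgroups of $D$ to $A$ and try to solve \eqref{therelation} by successive approximation, in the manner of Demu\v{s}kin and Labute \cite{lab}. At each step the obstruction is a combination of cyclic words. These form a projective $\OO[[D]]$-module, so the obstruction can be detected in characteristic zero, by the trace of a logarithm. There it vanishes, by a computation with the invariant map of class field theory. The use of the trace of the logarithm comes from the study of $K_1$ of $p$-adic group rings \cite{oliver}. The right hand side of \eqref{characters} is the multiplicative preprojective relation of Crawley-Boevey--Shaw \cite{cbs}.

Our coordinates are not canonical, and we do not locate the potentially semi-stable loci in them. Thus we do not pursue the application to the Breuil--M\'ezard conjecture made in \cite{pas}.

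\section{Notation}\label{notation}

All maps are continuous, all subgroups, submodules and ideals are closed, and tensor products of compact modules are completed. We put $[x,y]=x^{-1}y^{-1}xy$ in a group. Characters with values in $\Fp^\times$ are identified with their Teichm\"uller lifts. We use local duality and the local Euler characteristic formula freely, see \cite[Ch.~VII]{nsw}.

Let $N$ be the absolute Galois group of the maximal pro-$p$ extension of $F(\mu_p)$. Put $D=G/N$, let $P\subset D$ be the kernel of $\omega$ and let $m=[D:P]$. The group $N$ has no non-trivial pro-$p$ quotient, $\varepsilon$ is trivial on it, and $\mathrm{cd}_p\,N\le1$ by \cite[7.1.8]{nsw}. So if $D'\subset D$ is open, with preimage $G'$ in $G$, then $H^*(D',Y)=H^*(G',Y)$ for every finite $\Zp[D']$-module $Y$. In particular $\mathrm{cd}_p\,D=2$, the group $P$ is torsion free, and there is an isomorphism $\inv:H^2(D',\Zp(1))\to\Zp$. Restriction to an open subgroup multiplies $\inv$ by the index. We fix a basis of $\Zp(1)$. If $Y$ is a compact $\Zp[[D']]$-module, then $Y_\varepsilon$ denotes its largest quotient on which $D'$ acts by $\varepsilon$.

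Let $F_\infty$ be the unramified $\Zp$-extension of $F$ and let $Z=\Gal(F_\infty(\mu_p)/F)\cong\Zp\times\ZZ/m$. We fix $\varphi\in D$ lifting a generator of $Z$. The subgroup generated by $\varphi$ maps isomorphically to $Z$, and we identify the two. Put $\kappa=\varepsilon(\varphi)$.

Let $S$ be as in the introduction. We enlarge $k$ so that the irreducible constituents of $\sigma|_N$ are absolutely irreducible for all $\sigma\in S$. Let $I$ be the set of orbits of twisting by $\omega$ on $S$. For $i\in I$ choose a member $\sigma_i$, let $d_i$ be its dimension, let $m_i$ be the size of the orbit, and put
$$f_i=(m/m_i)\cdot(\text{the largest power of $p$ dividing $d_i$}).$$
Let $Z_i\subset Z$ be the subgroup of index $f_i$ and let $D_i$, $G_i$ be its preimages in $D$, $G$. Let $F_i$ be the fixed field of $G_i$. Then $D_i=P_i\rtimes\Delta_i$, where $P_i=D_i\cap P$ and $\Delta_i$ is the torsion subgroup of $Z_i$, which is cyclic of order $m_i$. Put $D_{ij}=D_i\cap D_j$, $\Delta_{ij}=\Delta_i\cap\Delta_j$ and $f_{ij}=\gcd(f_i,f_j)$.

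\begin{lem}\label{clifford}
We have $\sigma_i=\Ind_{G_i}^GV_i$, where $V_i|_N$ is irreducible, has stabilizer $D_i$ in $D$, and has dimension $v_i=d_i/f_i$ prime to $p$. The irreducible representations of $G$ whose restriction to $N$ contains $V_i$ are the members of the orbit $i$. They are the $\Ind_{G_i}^G(V_i\otimes\psi)$, where $\psi$ runs over the characters of $\Delta_i$. The representation $V_i$ of $G_i$ has a tamely ramified lift $\tilde V_i$ to $\OO$.
\end{lem}
\begin{proof}
Wild inertia acts trivially on $\sigma_i$. The image of $N$ in the tame quotient of $G$ has order prime to $p$, and the quotient by this image is the procyclic group $Z$. By Clifford theory $\sigma_i$ is induced from the preimage of some $Z'\subset Z$, and the inducing representation $V_i$ is irreducible on $N$ and has this preimage as its stabilizer. Hence $p\nmid\dim V_i$. Moreover, the irreducible representations above $V_i|_N$ correspond bijectively to the characters of the torsion subgroup of $Z'$, which are the powers of $\omega$. So this torsion subgroup has order $m_i$, and $Z'=Z_i$.

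The tame quotient of $G_i$ is $H\rtimes\Zp$ with $H$ of order prime to $p$. We may lift $V_i|_H$, and then lift the intertwining operator by which a generator of $\Zp$ acts. This gives $\tilde V_i$.
\end{proof}

Suppose that $\Delta_i$ acts on a pro-$p$ group. An element $w$ has \emph{weight} $\chi$ if $\delta(w)=w^{\chi(\delta)}$ for all $\delta\in\Delta_i$. We use the same word for eigenvectors in modules. Fix a generator $\delta$ of $\Delta_i$ and put
$$\av_\chi(w)=\Bigl(\prod_{s=0}^{m_i-1}\delta^s(w)^{\chi(\delta)^{-s}}\Bigr)^{1/m_i},\qquad \pr_\chi(w)=\lim_{s\to\infty}\av_\chi^{\circ s}(w),\qquad\pr=\pr_\omega.$$
Such averages occur in \cite{jw}, and their iteration in \cite{sharifi}. If $m_i=1$ then $\pr(w)=w$, and if $m_i=2$ then $\pr(w)=(w\delta(w)^{-1})^{1/2}$.

\begin{lem}\label{projector}
The limit $\pr_\chi(w)$ exists and has weight $\chi$. The map $\pr_\chi$ commutes with equivariant homomorphisms, fixes the elements of weight $\chi$, and is the usual projector on abelian groups. If $z$ is central then $\pr_\chi(wz)=\pr_\chi(w)\pr_\chi(z)$.
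\end{lem}
\begin{proof}
Let $C_\ell$ be the lower central series. If $w$ has weight $\chi$ modulo $C_\ell$, then $w$ and $C_\ell$ generate a $\Delta_i$-stable subgroup which is abelian modulo $C_{\ell+1}$. Hence $\av_\chi(w)$ is congruent to $w$ modulo $C_\ell$ and has weight $\chi$ modulo $C_{\ell+1}$. This proves the first assertion. The others hold already for $\av_\chi$.
\end{proof}

We now define the two sides of \eqref{therelation}. The group $P_i$ is the Galois group of the maximal pro-$p$ extension of $F_i(\mu_p)$. By the theorems of Demu\v{s}kin, Serre and Labute \cite[Thms.~7--9]{lab}, it has $g=g_i:=nf_im_i+2$ generators and one relation $r_i$, which is
$$\begin{array}{ll}
x_1^q[x_1,x_2]\cdots[x_{g-1},x_g]&\text{if }\varepsilon(P_i)=1+q\Zp,\ q=p^s>2,\\[2pt]
x_1^2x_2^4[x_2,x_3]\cdots[x_{g-1},x_g]&\text{if $g$ is odd},\\[2pt]
x_1^{2+2^s}[x_1,x_2]\cdots[x_{g-1},x_g]&\text{if $g$ is even, }\varepsilon(P_i)=\langle-1+2^s\rangle,\\[2pt]
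x_1^2[x_1,x_2]x_3^{2^s}[x_3,x_4]\cdots[x_{g-1},x_g]&\text{if $g$ is even, }\varepsilon(P_i)=\pm(1+2^s\ZZ_2).
\end{array}$$
In the last three lines $p=2$, and in the last two $s\geq2$. We assign characters $\chi_{i,s}$ of $\Delta_i$ to the letters $x_s$. For $p=2$ they are trivial. For odd $p$ we require that $\chi_{i,1}=\omega$, that $\chi_{i,2s-1}\chi_{i,2s}=\omega$ for all $s$, and that every character occurs $nf_i$ times among $\chi_{i,3},\dots,\chi_{i,g}$. This is possible: if $\omega|_{\Delta_i}$ is a square then $m_i$ is odd, and then $nf_i$ is even because $p-1$ divides $[F_i(\mu_p):\Qp]=nf_im_i$.

A \emph{type} is a tuple $t=(i,j,l,\chi)$, where $i,j\in I$, $l\in\ZZ/f_{ij}$ and $\chi$ is a character of $\Delta_{ij}$. We put $t^*=(j,i,-l,\omega\chi^{-1})$ and
$$n_t=\begin{cases}nf_i(v_i^2-1)&\text{if $i=j$ and $l=0$},\\ nd_id_j/f_{ij}&\text{otherwise}.\end{cases}$$
Then $n_t=n_{t^*}$. If $t=t^*$ then $n_t$ is even. Indeed, if $l\ne0$ then $f_i$ is even; if $l=0$ and $p=2$ then $v_i$ is odd; and if $p$ is odd then $nf_i$ is even, as we have just seen. Hence there is a set $Q$, having $n_t$ elements of each type $t$, with a fixed point free involution $a\mapsto a^*$ which exchanges the types $t$ and $t^*$. We choose a total order on $Q$, a subset $\Omega$ containing one element of each pair $\{a,a^*\}$, and integers $l(a)=-l(a^*)$ lifting the third entries of the types. Put
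$$c(a)=1,\qquad c(a^*)=-\kappa^{l(a)}\qquad\text{for }a\in\Omega.$$
Let $Q_i\subset Q$ consist of the elements whose type begins with $i$.

By Lemma \ref{clifford} we may label the elements of $S$ by the pairs $(i,\psi)$. Consider the quiver with vertex set $S$ and the following arrows:
\begin{itemize}
\item for $i\in I$ and $1\le s\le g_i$, an arrow $(i,\psi)\to(i,\chi_{i,s}\psi)$ for each $\psi$;
\item for $a\in Q$ of type $(i,j,l,\chi)$, an arrow $(j,\psi')\to(i,\psi)$ for each pair $\psi,\psi'$ such that $\psi=\chi\psi'$ on $\Delta_{ij}$.
\end{itemize}
The number of arrows from $\sigma$ to $\tau$ is
\begin{equation}\label{count}
n\dim\sigma\dim\tau+\delta_{\sigma,\tau}+\delta_{\sigma(1),\tau}=\dim_k\Ext^1_{G}(\sigma,\tau),
\end{equation}
where $\Ext_G$ is computed with coefficients in $k$. Let $T$ be the completed path algebra over $\OO$, with paths composed like maps and with vertex idempotents $e_\sigma$. We denote by $X_{i,s}\in T$ and $a\in T$ the sums of the arrows in the two items above. Put $e_i=\sum_\psi e_{(i,\psi)}$, and $\delta_i=\sum_\psi\psi(\delta)e_{(i,\psi)}$ for $\delta\in\Delta_i$. Then $X_{i,s}$ has weight $\chi_{i,s}$ under conjugation, and $\delta_ia\delta_j^{-1}=\chi(\delta)a$ for $\delta\in\Delta_{ij}$. When computing in a corner such as $e_iTe_i$ we write $1$ for $e_i$.

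Let $E(X)=\exp(\sum_{s\geq 0}X^{p^s}/p^s)\in\Zp[[X]]$ be the Artin--Hasse series and let $E^{-1}$ be the inverse function. Since $E(\zeta X)=E(X)^\zeta$ for $\zeta\in\mu_{p-1}$, both preserve weights. In the pro-$p$ group $1+\rad(e_iTe_i)$ we put $x_{i,s}=E(X_{i,s})$ and
\begin{equation}\label{sides}
w_i=\pr\bigl(r_i(x_{i,1},\dots,x_{i,g_i})\bigr),\qquad\Phi_i=\pr\Bigl(\prod_{a\in Q_i}(1+aa^*)^{c(a)}\Bigr).
\end{equation}
The element $E^{-1}(w_i)-E^{-1}(\Phi_i)$ has weight $\omega$. So it is a sum of elements $z_\sigma\in e_{\sigma(1)}Te_\sigma$, with $\sigma$ running over the orbit $i$. We define
$$\Pi=T/(w_i-\Phi_i:i\in I)=T/(z_\sigma:\sigma\in S).$$

Let $\fa$ be the ideal of $T/\varpi$ generated by the arrows. If the reduction of an element of $T$ lies in $\fa^2$, we call its image in $\fa^2/\fa^3$ the \emph{quadratic part}.

\begin{remar}\label{nonzero}
The quadratic part of $E^{-1}(w_i)$ is the sum of the terms $X_{i,s}X_{i,s+1}-X_{i,s+1}X_{i,s}$ given by the commutators in $r_i$, together with $X_{i,1}^2$ in the last three cases. Thus $e_{\sigma(1)}E^{-1}(w_i)e_\sigma$ has a non-zero quadratic part for every $\sigma$ in the orbit $i$, and no arrow coming from $Q$ occurs in it.
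\end{remar}

\section{Demu\v{s}kin groups}

We fix $i\in I$. By local class field theory, the Frattini quotient of $P_i$ is the $\Delta_i$-module $F_i(\mu_p)^\times/p\cong\Fp[\Delta_i]^{nf_i}\oplus\Eins\oplus\omega$. Lift a basis of eigenvectors to $P_i$ using Lemma \ref{projector}. This gives a free pro-$p$ group $\FF_i$ of rank $g=g_i$ with an action of $\Delta_i$, and an equivariant surjection $\FF_i\to P_i$. The dual of $H^2(P_i,\Fp)$ is a line of weight $\omega$. So, again by Lemma \ref{projector}, the kernel is generated as a normal subgroup by an element $\tilde r_i$ of weight $\omega$.

Since $\mathrm{cd}\,P_i=2$, the abelianization of the kernel is the free $\Zp[[P_i]]$-module on $\tilde r_i$. For a compact module $Y$ the five term exact sequence therefore gives an isomorphism
\begin{equation}\label{ev}
\ev:H^2(P_i,Y)\overset{\cong}{\longrightarrow}Y/\{c(\tilde r_i):c\in Z^1(\FF_i,Y)\}.
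\end{equation}
It sends an extension of $P_i$ by $Y$ to the value of $\tilde r_i$ on lifts of the generators.

\begin{lem}\label{cocycles}
The right hand side of \eqref{ev} is $Y_\varepsilon$. If $Y$ is a compact $\Zp[[D_i]]$-module, and $y\in Y$ has weight $\omega$ and maps to zero in $Y_\varepsilon$, then $y=c(\tilde r_i)$ for a $\Delta_i$-equivariant cocycle $c:\FF_i\to Y$.
\end{lem}
\begin{proof}
We have $c(\tilde r_i)=\sum_s\partial_s\,c(x_s)$, where the $\partial_s\in\Zp[[P_i]]$ are the Fox derivatives of $\tilde r_i$ with respect to a basis $x_s$. Since $H^2(P_i,\Zp(1))\cong\Zp$, it follows from \eqref{ev} that $\varepsilon(\partial_s)=0$. Thus the right hand side of \eqref{ev} surjects onto $Y_\varepsilon$. For finite $Y$ the two groups have the same order by local duality, and the general case follows by a limit.

For an element of weight $\omega$, vanishing in $Y_\varepsilon$ means the same for $D_i$ and for $P_i$. So $y=c(\tilde r_i)$ for some cocycle $c$. As $y$ and $\tilde r_i$ both have weight $\omega$, we may average $c$ over $\Delta_i$.
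\end{proof}

The next lemma is a form of the classification of Demu\v{s}kin groups with operators, see \cite{boe}. We include a proof, as we need the exact word and its normalization.

\begin{lem}\label{normal}
We may choose $\tilde r_i$, and a basis $x_1,\dots,x_g$ of $\FF_i$ with $x_s$ of weight $\chi_{i,s}$, so that $\tilde r_i=\pr(r_i(x_1,\dots,x_g))$ and
\begin{equation}\label{normalization}
\ev=(v_i/m_i)\inv\quad\text{on }H^2(P_i,\Zp(1)).
\end{equation}
\end{lem}
\begin{proof}
Both sides of \eqref{normalization} are isomorphisms onto $\Zp$. So \eqref{normalization} holds after raising $\tilde r_i$ to a power in $\Zp^\times$. It remains to find the basis. If $p=2$ then $\Delta_i$ is trivial, and two relations defining the same Demu\v{s}kin group differ by an automorphism of the free group \cite[Thm.~2]{lab}.

Let $p$ be odd. Put $\FF^{(1)}=\FF_i$, $\FF^{(j+1)}=(\FF^{(j)})^q[\FF^{(j)},\FF_i]$ and $\gr_j=\FF^{(j)}/\FF^{(j+1)}$. Let $\pi:\gr_j\to\gr_{j+1}$ be the $q$-th power map, which is linear. The class of $\tilde r_i$ in $\gr_2=\pi\gr_1\oplus\bigwedge^2\gr_1$ is $\pi\xi_1+\beta$, where $\xi_1$ is part of a basis, $\beta$ is non-degenerate, and both have weight $\omega$. Splitting off hyperbolic planes spanned by eigenvectors, we extend $\xi_1$ to a basis of eigenvectors such that $\beta=\sum_s\xi_{2s-1}\wedge\xi_{2s}$. We may permute the planes other than the first, and replace $(\xi,\xi')$ by $(\xi',-\xi)$ in any of them, so as to give $\xi_s$ the weight $\chi_{i,s}$. Lift $\xi_s$ to $x_s$ of the same weight. Then $\tilde r_i\equiv\pr(r_i(x))$ modulo $\FF^{(3)}$.

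Suppose that this congruence holds modulo $\FF^{(j)}$, with $j\ge3$. The discrepancy in $\gr_j$ has weight $\omega$. Multiplying each $x_s$ by some $t_s\in\FF^{(j-1)}$ changes $r_i(x)$ by
$$\pi t_1+\sum_s\bigl([t_{2s-1},\xi_{2s}]+[\xi_{2s-1},t_{2s}]\bigr)\in\gr_j,$$
and every element of $\gr_j$ has this form by \cite[Prop.~5]{lab}. Taking components of weight $\omega$, we can remove the discrepancy using classes $t_s\in\gr_{j-1}$ of weight $\chi_{i,s}$. Replace $x_s$ by $\pr_{\chi_{i,s}}(x_st_s)$. By Lemma \ref{projector} the congruence now holds modulo $\FF^{(j+1)}$. The process converges.
\end{proof}

We fix these choices for the rest of the paper.

\section{The group algebra}

Let $\Sigma$ be the set of $D$-conjugates of the $N$-representations $V_i$. Each $V\in\Sigma$ has a lift $\tilde V$, conjugate to one of the $\tilde V_i$, on which $N$ acts through a group of order prime to $p$. Let $B$ be the largest quotient of $\OO[[N]]$ whose simple modules lie in $\Sigma$. It surjects onto $B_0=\prod_{V\in\Sigma}\End_\OO(\tilde V)$, and the kernel $J$ is contained in the radical and is stable under $G$. Since $B_0$ is a separable $\OO$-algebra, the surjection has a section, and any two sections are conjugate under $1+J$.

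Lemma \ref{clifford} implies that $A=B\otimes_{\OO[[N]]}\OO[[G]]$. A continuous set-theoretic section of $G\to D$ identifies $A$ with $B\otimes_\OO\OO[[D]]$ as a $B$-module. For $g\in D$ the subsets $Bg$ and $J^\ell g$ of $A$ do not depend on a lift of $g$ to $G$. We say that their elements are \emph{homogeneous of degree} $g$.

\begin{lem}\label{free}
Let $V,V'\in\Sigma$. Let $G'\supset N$ be an open subgroup of $G$ to which $\tilde V$ and $\tilde V'$ extend, and let $D'=G'/N$. Write the $(V,V')$-component of the $B_0$-bimodule $J/J^2$ as $\Hom_\OO(\tilde V',\tilde V)\otimes M(V,V')$, with $G'$ acting diagonally. Then $M(V,V')$ is a free $\OO[[D']]$-module of rank $n[D:D'](\dim V\dim V'-\delta_{V,V'})$.
\end{lem}
\begin{proof}
Let $Y$ be a finite $\OO[D']$-module and let $X=\Hom_\OO(\tilde V',\tilde V)\otimes Y$, a $B_0$-bimodule. Cocycles $N\to X$ correspond to derivations $\OO[[N]]\to X$. These factor through $B$, because the simple modules of $B_0\ltimes X$ lie in $\Sigma$. Using a section of $B\to B_0$, and the fact that the derivations of $B_0$ are inner, we get
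$$H^1(N,X)=\Hom_{B_0\text{-}B_0}(J/J^2,X)=\Hom_\OO(M(V,V'),Y).$$
Write $\Hom_\OO(\tilde V',\tilde V)=H_0\oplus H$, where $N$ acts trivially on $H_0$ and has no invariants in $H/\varpi$. Then $H^1(N,H_0\otimes Y)=0$ and $H^0(N,H\otimes Y)=0$. By inflation and restriction,
$$\Hom_{D'}(M(V,V'),Y)=H^1(G',H\otimes Y).$$
Now $H^0(G',H\otimes Y)=0$, and $H^2(G',H\otimes Y)=0$ by duality, since $\varepsilon$ is trivial on $N$. So this functor of $Y$ is exact and $M(V,V')$ is projective. The simple $\OO[[D']]$-modules are one-dimensional. On each of them the value of the functor has dimension $n[D:D']\operatorname{rank}H$, by the Euler characteristic formula. This gives the assertion.
\end{proof}

\begin{lem}\label{tensor}
The algebra $B$ is isomorphic to the completed tensor algebra of $J/J^2$ over $B_0$. In particular, $B$ and $A$ are $\OO$-torsion free.
\end{lem}
\begin{proof}
Let $B'$ be the tensor algebra and $J'$ its augmentation ideal. By Lemma \ref{free} the $B_0$-bimodule $J/J^2$ is $\OO$-torsion free, hence projective. So there is a surjection $B'\to B$ inducing $B'/J'^2\cong B/J^2$. The kernel of $B'^\times\to B^\times$ is pro-$p$ and $\mathrm{cd}_p\,N\le1$, so $N\to B^\times$ lifts to $B'^\times$. The resulting map $\OO[[N]]\to B'$ is surjective, as it is surjective modulo $J'^2$. It factors through $B$, as the simple $B'$-modules lie in $\Sigma$. Thus $B'\to B$ has a surjective section.
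\end{proof}

Choose orthogonal idempotents $e_i\in B$ lifting projectors of rank one in $\End_\OO(\tilde V_i)$, and put $e=\sum_ie_i$. The identity of $B$ is a sum of orthogonal idempotents, of which $d_i$ are conjugate to $e_i$ by homogeneous units of $A$, for each $i$. Hence $AeA=A$, and $A$ is Morita equivalent to $eAe$.

If $g\in G_i$ then $ge_ig^{-1}$ is conjugate to $e_i$ under $B^\times$. So $e_iAe_i$ has homogeneous units of every degree in $D_i$. Let $U_i$ be the group of those which act as the identity on the line $e_i\tilde V_i$. There is an exact sequence
\begin{equation}\label{units}
1\to1+e_iJe_i\to U_i\to D_i\to1,
\end{equation}
and $eAe/eJAe=\prod_i\OO[[D_i]]$. We fix a splitting $\delta\mapsto\delta_i$ of \eqref{units} over $\Delta_i$.

For $l\in\ZZ$ put
$$\gr^\ell_{ij}(l)=e_iJ^\ell\varphi^le_j/e_iJ^{\ell+1}\varphi^le_j,\qquad\gr^\ell_i=\gr^\ell_{ii}(0).$$
The group $D_{ij}$ acts on $\gr^\ell_{ij}(l)$ by $u\cdot y=uy(\varphi^{-l}u\varphi^l)^{-1}$, where the outer factors are lifted to $U_i$ and $U_j$. For $\delta\in\Delta_{ij}$ this is $y\mapsto\delta_iy\delta_j^{-1}$, which also makes sense on $e_iAe_j$. We have $\gr^1_{ij}(l)\cong M(V_i,\varphi^lV_j)$. By Lemma \ref{free} this is a free $\OO[[D_{ij}]]$-module of rank $n_t$, for any type $t=(i,j,l,\chi)$. Let $M_t$ be the subspace of weight $\chi$ in its cosocle, so that $\dim_kM_t=n_t$. If $l'\equiv l\pmod{f_{ij}}$, then multiplication by suitable elements of $Z_i$ on the left and of $Z_j$ on the right carries $\gr^1_{ij}(l)$ to $\gr^1_{ij}(l')$. It preserves weights and the radical filtration. In this way $M_t$ is independent of the integer $l$, up to an isomorphism which is well defined up to a scalar.

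A \emph{frame} consists of the following data:
\begin{itemize}
\item for each $i$ and $s$, an element $x_{i,s}\in U_i$ of weight $\chi_{i,s}$ which lifts the image of $x_s\in\FF_i$ in $P_i$;
\item for each $a\in Q$ of type $(i,j,l,\chi)$, an element $a\in e_iJ\varphi^{l(a)}e_j$ of weight $\chi$, such that the elements of type $t$ give a basis of $M_t$ for every $t$.
\end{itemize}
Frames exist by Lemma \ref{projector}. A frame defines a homomorphism $T\to eAe$, which sends $\delta_i$, $x_{i,s}$ and $a$ to the elements of the same name.

\begin{lem}\label{minimal}
This homomorphism is surjective, and the ideal $\fq$ generated by $Q$ satisfies $\fq^\ell\twoheadrightarrow eJ^\ell Ae$. Suppose that for every $\sigma\in S$ the kernel contains an element $y_\sigma\in e_{\sigma(1)}Te_\sigma$ with non-zero quadratic part. Then the $y_\sigma$ generate the kernel. Moreover, for every $\tau$ the quadratic part of $y_\sigma$ gives a perfect duality between the span of the arrows $\tau\to\sigma(1)$ and the span of the arrows $\sigma\to\tau$.
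\end{lem}
\begin{proof}
The $\delta_i$ and the $x_{i,s}$ generate $\prod_i\OO[[D_i]]$. Since the $\varphi^l$ represent $D_i\backslash D/D_j$, Nakayama's lemma shows that the elements $a$ generate $eJAe/eJ^2Ae$ as a bimodule. As $(eJAe)^\ell=eJ^\ell Ae$, the first assertion follows.

Let $K$ be the kernel of $T/\varpi\to eAe/\varpi$. By \eqref{count} we have $K\subset\fa^2$. As for any minimal presentation by a quiver, $e_\tau(K/(\fa K+K\fa))e_\sigma$ is dual to $\Ext^2_{A/\varpi}(\sigma,\tau)$, and its map to $\fa^2/\fa^3$ is dual to the Yoneda product. The $A/\varpi$-modules are closed under extensions among $k$-representations of $G$, so $\Ext^2_{A/\varpi}(\sigma,\tau)$ injects into $\Ext^2_G(\sigma,\tau)$. By local duality the latter is zero unless $\tau=\sigma(1)$, in which case it is one-dimensional. Also, the pairings
$$\Ext^1_G(\tau,\sigma(1))\times\Ext^1_G(\sigma,\tau)\to\Ext^2_G(\sigma,\sigma(1))$$
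are perfect. Hence the $y_\sigma$ generate $K$, and their quadratic parts are as claimed. Since $A$ is $\OO$-torsion free, $K$ is the reduction of the kernel of $T\to eAe$. Nakayama's lemma finishes the proof.
\end{proof}

Given a frame, we also write $w_i$ and $\Phi_i$ for the images of the elements \eqref{sides}. Then $\Phi_i\in1+e_iJ^2e_i$. By Lemma \ref{normal}, $w_i$ is the image of $\tilde r_i$, and so lies in $1+e_iJe_i$. Our task is to find a frame with $w_i=\Phi_i$ for all $i$.

\section{Traces}

For $\ell\geq1$ let $Y^\ell$ be the quotient of $J^\ell/J^{\ell+1}$ by its additive commutators with $B_0$. By Lemma \ref{tensor},
$$Y^\ell=\bigoplus_{W_1,\dots,W_\ell\in\Sigma}M(W_1,W_2)\otimes M(W_2,W_3)\otimes\dots\otimes M(W_\ell,W_1).$$
Conjugation defines an action of $D$ on $Y^\ell$. It commutes with the operator $\rot$ which moves the first factor to the end. We put $C^\ell=Y^\ell/(1-\rot)Y^\ell$.

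The $D$-orbits on $\Sigma$ are represented by the $V_i$, with stabilizers $D_i$. The orbits on $\Sigma\times\Sigma$ are represented by the pairs $(V_i,\varphi^lV_j)$ with $l$ modulo $f_{ij}$, with stabilizers $D_{ij}$. Sorting the summands by $W_1$, or for $\ell\geq2$ by $(W_1,W_2)$, we obtain
\begin{equation}\label{shapiro}
Y^\ell_\varepsilon=\bigoplus_i(\gr_i^\ell)_\varepsilon,\qquad Y^\ell_\varepsilon=\bigoplus_{i,j,l}\bigl(\gr^1_{ij}(l)\otimes\gr^{\ell-1}_{ji}(-l)\bigr)_\varepsilon.
\end{equation}
In the second sum $u\in D_{ij}$ acts on the second factor through $\varphi^{-l}u\varphi^l$. We write $[y]$ for the class of $y\in J^\ell$ in $Y^\ell_\varepsilon$.

Let a frame be given and let $\ell\ge2$. The elements $a$ generate the first factors in \eqref{shapiro}, and the group action can be moved to the second factors. Hence every element of $Y_\varepsilon^\ell$ can be written as
\begin{equation}\label{span}
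\sum_{a\in Q}[ah_a],\qquad h_a\in e_jJ^{\ell-1}\varphi^{-l(a)}e_i\text{ of the same weight as }a^*,
\end{equation}
where $i,j$ are the first two entries of the type of $a$. Writing $a=b\varphi^{l(a)}$ and $h_a=\varphi^{-l(a)}b'$ with $b,b'\in B$, we find that
\begin{equation}\label{rotate}
\rot[ah_a]=[b'b]=\kappa^{l(a)}[h_aa].
\end{equation}

In the rest of this section $D'=\bigcap_iP_i$. This is an open normal subgroup of $D$ which acts trivially on $\Sigma$.

\begin{lem}\label{cyclic}
The $\OO[[D]]$-module $C^\ell$ is projective.
\end{lem}
\begin{proof}
By Lemma \ref{free}, each $M(V,V')$ is the free compact $\OO$-module on a finite union of copies of $D'$. Thus $Y^\ell$ is the free compact $\OO$-module on a profinite set of words, on which $D'$ acts freely, and $C^\ell$ is the free compact $\OO$-module on the set of these words up to rotation. If $u\in D'$ fixes a word up to rotation, then $u^\ell=1$. Hence $u=1$, as $D'$ is torsion free. A free action of a profinite group on a profinite set has a continuous section, so $C^\ell$ is projective over $\OO[[D']]$.

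Since $\mathrm{cd}_p\,D=2$, the functor $X\mapsto\Ext^s_{\OO[[D]]}(C^\ell,X)=H^s(D,\Hom_\OO(C^\ell,X))$ on finite modules vanishes for $s>2$. If it vanishes in degree $s+1$ then it is right exact in degree $s$. For $s\geq1$ it kills $\Ind_{D'}^DX$, which surjects onto $X$. So it vanishes for $s=2$, and then for $s=1$.
\end{proof}

We say that a frame is \emph{$\ell$-good} if $w_i\equiv\Phi_i\pmod{J^\ell}$ for all $i$. Every frame is $1$-good. The \emph{obstruction} of an $\ell$-good frame is $o^\ell=\sum_i[w_i-\Phi_i]\in Y^\ell_\varepsilon$.

\begin{prop}\label{key}
The obstruction of any $\ell$-good frame lies in $(1-\rot)Y^\ell_\varepsilon$.
\end{prop}
\begin{proof}
By Lemma \ref{cyclic} the compact module $C^\ell_\varepsilon=Y^\ell_\varepsilon/(1-\rot)Y^\ell_\varepsilon$ is $\OO$-torsion free. So it suffices to show that every $\OO[[D]]$-linear map $\Tr:C^\ell\to\OO(1)$ kills $o^\ell$.

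Let $[B,J]$ be the span of the additive commutators of $B$ and $J$. By Lemma \ref{tensor}, the $D$-module $J/([B,J]+J^{\ell+1})$ has a filtration with graded pieces $C^1,\dots,C^\ell$. This filtration splits by Lemma \ref{cyclic}. So we may extend $\Tr$ to an equivariant map $J\to\OO(1)$ which kills $[B,J]$ and $J^{\ell+1}$. If $y$ and $y'$ are homogeneous of degrees $g$ and $g^{-1}$, and one of them lies in $JA$, then
\begin{equation}\label{twisted}
\Tr(yy')=\varepsilon(g)\Tr(y'y).
\end{equation}
Define $\lambda:1+J\to L(1)$ by
$$\lambda(1+y)=\sum_{s=1}^\ell(-1)^{s-1}\Tr(y^s)/s.$$
By the Campbell--Hausdorff formula $\lambda$ is a homomorphism. Since $\Tr(o^\ell)=\sum_i\lambda(w_i\Phi_i^{-1})$, it is enough to prove that $\sum_i\lambda(\Phi_i)=0$ and $\sum_i\lambda(w_i)=0$.

By \eqref{twisted} the restriction of $\lambda$ to $1+e_iJe_i$ is $U_i$-equivariant, so $\lambda\circ\pr=\lambda$ on this group. Also by \eqref{twisted}, $\lambda(1+aa^*)=\kappa^{l(a)}\lambda(1+a^*a)$. By the definition of $c(a)$, the contributions of $a$ and $a^*$ to $\sum_i\lambda(\Phi_i)$ cancel.

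We turn to the second sum. Choose a section of $B\to B_0$, and extend $\lambda$ to $B^\times=(1+J)\rtimes B_0^\times$ by letting it vanish on $B_0^\times$. This is a homomorphism, since $\lambda$ is invariant under conjugation by $B^\times$. It does not depend on the section, since all sections are conjugate. Therefore $\lambda(ubu^{-1})=\varepsilon(g)\lambda(b)$ for every homogeneous unit $u\in A$ of degree $g$.

Let $\eta\in B$ be an idempotent. The homogeneous units of $\eta A\eta$ with degree in $D'$ form an extension $U(\eta)$ of $D'$ by $(\eta B\eta)^\times$, because $D'$ acts trivially on $\Sigma$. If $\eta$ and $\eta'$ are orthogonal, then addition embeds $U(\eta)\times_{D'}U(\eta')$ into $U(\eta+\eta')$. Taking $\eta'=1-\eta$, we see that $b\mapsto\lambda(b+1-\eta)$ is an equivariant homomorphism on $(\eta B\eta)^\times$. Pushing out $U(\eta)$ along it gives a class $\theta(\eta)\in H^2(D',L(1))$. These classes have the following properties.
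\begin{itemize}
\item[(i)] If $\eta,\eta'$ are orthogonal then $\theta(\eta+\eta')=\theta(\eta)+\theta(\eta')$. This follows from the embedding above.
\item[(ii)] If $u$ is a homogeneous unit of $A$ then $\theta(u\eta u^{-1})=\theta(\eta)$. Indeed, the two classes differ by the action of the degree of $u$ on $H^2(D',L(1))$. This action is trivial, as restriction from $H^2(D,L(1))$ is bijective.
\item[(iii)] We have $\theta(1)=0$. Indeed, $\lambda$ is trivial on the image of $N$, because $N$ has no non-trivial pro-$p$ quotient. So the map from the preimage of $D'$ in $G$ to $U(1)$ induces a splitting of the push-out.
\end{itemize}
Decomposing $1\in B$ into conjugates of the $e_i$, we obtain $\sum_id_i\theta(e_i)=0$.

Let $\theta_i\in H^2(P_i,L(1))$ be obtained by restricting \eqref{units} to $P_i$ and pushing out along $\lambda$. Its restriction to $D'$ is $\theta(e_i)$, and $\ev(\theta_i)=\lambda(w_i)$. Since $[D:P_i]=f_im_i$, the normalization \eqref{normalization} gives
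$$0=\sum_id_i[P_i:D']\inv(\theta_i)=[D:D']\sum_i\frac{v_i}{m_i}\inv(\theta_i)=[D:D']\sum_i\lambda(w_i).$$
This finishes the proof.
\end{proof}

\section{The relations}

We will alter a frame in two ways. The first changes only the $x_{i,s}$.

\begin{lem}\label{movex}
Suppose that $y_i\in\gr^\ell_i$ has weight $\omega$ and maps to zero in $(\gr_i^\ell)_\varepsilon$. Then the $x_{i,s}$ in a frame can be multiplied by elements of $1+e_iJ^\ell e_i$ so that $w_i$ changes by $y_i$ modulo $J^{\ell+1}$. In particular, an $\ell$-good frame with $o^\ell=0$ can be made $(\ell+1)$-good in this way.
\end{lem}
\begin{proof}
The frame gives an equivariant homomorphism $\FF_i\to U_i/(1+e_iJ^{\ell+1}e_i)$. Multiply it by the cocycle with values in $\gr^\ell_i$ provided by Lemma \ref{cocycles}, and lift the images of the generators to $U_i$ using Lemma \ref{projector}. For the last assertion, note that the class of $\Phi_i-w_i$ in $\gr_i^\ell$ has weight $\omega$, and use the first decomposition in \eqref{shapiro}.
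\end{proof}

The second changes only the elements $a$. Given $h_a$ as in \eqref{span}, we substitute
\begin{equation}\label{movea}
a\mapsto a-\kappa^{-l(a)}h_{a^*},\qquad a^*\mapsto a^*+h_a\qquad(a\in\Omega).
\end{equation}

\begin{prop}\label{quadratic}
After replacing $L$ by its unramified quadratic extension, there is a $3$-good frame. No extension is needed if $n_t=0$ for all $t$ with $t=t^*$.
\end{prop}
\begin{proof}
On $Y^1$ we have $\rot=1$. So Proposition \ref{key} and Lemma \ref{movex} give a $2$-good frame. Then $w_i\in1+J^2$, and the frame stays $2$-good for any choice of the elements $a$. In $Y:=Y^2_\varepsilon$ put
$$\beta=\sum_i[w_i-1],\qquad\gamma=\sum_{a\in\Omega}[aa^*].$$
By \eqref{rotate} we have $\sum_i[\Phi_i-1]=(1-\rot)\gamma$. Hence $\beta=(1-\rot)\alpha$ for some $\alpha\in Y$, by Proposition \ref{key}. We will choose the elements $a$ so that
\begin{equation}\label{goal}
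\gamma\equiv\alpha\pmod{(1+\rot)Y}.
\end{equation}
Since $\rot^2=1$, this gives $o^2=0$, and Lemma \ref{movex} then proves the proposition.

Let $\Fil^s\subset Y$ be the sum of the images of $\gr^1_{ij}(l)\otimes\rad^s\gr^1_{ji}(-l)$ in \eqref{shapiro}. The radical of $\OO[[D_{ij}]]$ is generated by $\varpi$ and the $u-1$ with $u\in D_{ij}\cap P$. Letting $u-1$ act on the first factor has the same effect in $Y$ as letting $\varepsilon(u)u^{-1}-1$ act on the second. So the image of $\rad^s\otimes\rad^{s'}$ lies in $\Fil^{s+s'}$. In particular the filtration is stable under $\rot$, and
$$Y/\Fil^1=\bigoplus_tM_t\otimes_kM_{t^*}.$$
On each summand $\rot$ is a non-zero scalar times the map exchanging the factors. Write $\alpha_t$ and $\beta_t$ for the components of $\alpha$ and $\beta$.

We claim that every $\beta_t$ is a non-degenerate tensor. Suppose not, and write $\beta=\sum_a[ah_a]$ as in \eqref{span}. After a change of basis of $M_t$, there is $b\in Q$ of type $t$ such that the class of $h_b$ lies in the radical of $\gr^1_{ji}(-l(b))$. Modulo $J^2A$ we can therefore lift the $h_a$ to elements $\tilde h_a\in\fq$ in such a way that $\tilde h_b$ reduces into $\fa^2$. By Lemma \ref{movex} we may assume that $w_i-1$ is congruent modulo $J^3$ to the component of weight $\omega$ of $\sum_{a\in Q_i}ah_a$. Then for each $\sigma$ in the orbit $i$ the kernel of $T\to eAe$ contains an element
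$$y_\sigma\in e_{\sigma(1)}\Bigl(E^{-1}(w_i)-\sum_{a\in Q_i}a\tilde h_a+\fq^3\Bigr)e_\sigma.$$
The quadratic parts of the $y_\sigma$ are non-zero by Remark \ref{nonzero}. The arrows which make up $b$ do not occur as left factors in any of them. This contradicts Lemma \ref{minimal} and proves the claim.

We now solve \eqref{goal} modulo $\Fil^1$. If $t\ne t^*$ then
$$\alpha_t+\alpha_{t^*}\equiv\alpha_t-\rot\alpha_{t^*}=\beta_t$$
modulo the image of $1+\rot$. In the same way $\gamma_t+\gamma_{t^*}$ is congruent to a combination, with fixed non-zero coefficients, of the tensors $a\otimes a^*$ with $a$ of type $t$. So we take bases of $M_t$ and $M_{t^*}$ which are dual for $\beta_t$, and rescale them.

If $t=t^*$ then $\rot$ is the exchange of factors up to sign. If $p$ is odd and the sign is $+$, then the cokernel of $1+\rot$ is $\bigwedge^2M_t$. Thus $\alpha_t$ is a non-degenerate alternating tensor, and we take a symplectic basis. Otherwise the cokernel is $\Sym^2M_t$. Thus $\alpha_t$ is a quadratic form on the dual of $M_t$, whose polar form $\beta_t$ is non-degenerate. As $n_t$ is even, this quadratic form is hyperbolic over the quadratic extension of $k$, also for $p=2$. All our constructions commute with unramified extension of $\OO$, so we may make this extension and take a hyperbolic basis.

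Finally suppose that $\alpha-\gamma\in\Fil^s+(1+\rot)Y$ with $s\geq1$. Write the part in $\Fil^s$ in the form \eqref{span}, with the classes of the $h_a$ in $\rad^s$. By \eqref{rotate}, the substitution \eqref{movea} adds to $\gamma$ the element
$$\sum_{a\in\Omega}\bigl([ah_a]-\rot[a^*h_{a^*}]\bigr)\pmod{\Fil^{2s}}.$$
This is congruent to $\sum_{a\in Q}[ah_a]$ modulo $(1+\rot)Y$. So we may increase $s$ by one. The substitutions converge, and $(1+\rot)Y$ is closed, so \eqref{goal} holds in the limit.
\end{proof}

From now on we assume that $L$ is large enough for a $3$-good frame to exist.

\begin{thm}\label{algebra}
There is a frame with $w_i=\Phi_i$ for all $i\in I$. It induces an isomorphism $\Pi\cong eAe$.
\end{thm}
\begin{proof}
Take an $\ell$-good frame with $\ell\geq3$. By Proposition \ref{key} we have $o^\ell=(1-\rot)\sum_{a\in Q}[ah_a]$, with $h_a$ as in \eqref{span}. Make the substitution \eqref{movea}. The result is an $\ell$-good frame with the same $w_i$. Terms involving two of the $h_a$ lie in $J^{2\ell-2}\subset J^{\ell+1}$. The projector $\pr$ does not affect classes in $Y^\ell_\varepsilon$. So by Lemma \ref{projector} the change in $\sum_i\Phi_i$ has the class
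$$\sum_{a\in\Omega}\Bigl([ah_a]-\kappa^{-l(a)}[h_{a^*}a^*]-\kappa^{l(a)}[h_aa]+[a^*h_{a^*}]\Bigr).$$
By \eqref{rotate} this equals $o^\ell$. Thus the new frame has obstruction zero, and Lemma \ref{movex} makes it $(\ell+1)$-good. We have changed the frame only by elements of $J^{\ell-1}A$. Hence the process converges to a frame with $w_i=\Phi_i$.

For this frame the $z_\sigma$ lie in the kernel of $T\to eAe$. Their quadratic parts are non-zero by Remark \ref{nonzero}. By Lemma \ref{minimal} they generate the kernel.
\end{proof}

\section{Versal deformation rings}

Let $\rho$ be a $k$-representation of $G$ of dimension $d$ with semi-simplification $\bigoplus_{\sigma\in S}\sigma^{\oplus\nu_\sigma}$, where $\nu_\sigma\geq0$. Every $\rho$ has this form for a suitable $S$ once $k$ is large enough. For each arrow $\sigma\to\tau$ take a $\nu_\tau\times\nu_\sigma$ matrix of indeterminates. Let $\mathbf y$ be this collection of matrices and let $\PP$ be the power series ring over $\OO$ in their entries.

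By Theorem \ref{algebra}, $e\rho$ is a $\Pi$-module, and $\dim e_\sigma\rho=\nu_\sigma$. Choose bases of the spaces $e_\sigma\rho$, and let $\mathbf y_0$ be a lift to $\OO$ of the matrices by which the arrows act. If $\rho$ is semi-simple we take $\mathbf y_0=0$. Long paths act by zero on $e\rho$, so the matrices $z_\sigma(\mathbf y_0+\mathbf y)$ over $\PP$ are defined. Let $R_\rho$ be the quotient of $\PP$ by their entries.

\begin{thm}\label{versal}
If $\rho$ is semi-simple then $R^{\ver}\cong R_\rho$, and this presentation has $\dim H^1(G,\ad\rho)$ variables and $\dim H^2(G,\ad\rho)$ equations. In general $R_\rho$ is a power series ring over $R^{\ver}$ in $\sum_\sigma\nu_\sigma^2-\dim\End_G(\rho)$ variables, and the framed deformation ring of $\rho$ is a power series ring over $R_\rho$ in $d^2-\sum_\sigma\nu_\sigma^2$ variables.
\end{thm}
\begin{proof}
A deformation of $\rho$ to a local artinian $\OO$-algebra is an $A$-module. The Morita equivalence $W\mapsto eW$ and its inverse are tensor products with finitely generated projective modules. So they preserve freeness over the artinian ring and commute with base change. Hence $\rho$ and the $\Pi$-module $e\rho$ have the same deformation functor.

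The ring $R_\rho$ represents deformations $W$ of $e\rho$ together with bases of the $e_\sigma W$ lifting the chosen ones. Forgetting the bases is a smooth morphism of functors. The kernel on tangent spaces is $\bigl(\prod_\sigma\End_k(e_\sigma\rho)\bigr)/\End_G(\rho)$, which is zero if $\rho$ is semi-simple. By the definition and uniqueness of the hull \cite[\S2]{schlessinger}, this gives the assertions about $R^{\ver}$. For the same reason the framed ring is a power series ring over $R^{\ver}$ in $d^2-\dim\End_G(\rho)$ variables. For semi-simple $\rho$, the number of variables is given by \eqref{count}, and the number of equations is $\sum_\sigma\nu_\sigma\nu_{\sigma(1)}=\dim H^2(G,\ad\rho)$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remar}
Suppose that $\mu_p\subset F$ and that $S$ consists of characters. Then $d_i=f_i=m_i=1$ and no extension of $L$ is needed. We may take $l(a)=0$, and a change of variables replaces $E(X)$ by $1+X$. This gives \eqref{characters}. For $F=\mathbb Q_2$ and $\rho=\chi_1\oplus\chi_2$, put $u_i=x_{i,1}x_{i,2}^2$. The equations become $u_1^2=1+aa^*$ and $(u_1u_2)^2=1$ in a ring with eight variables. With $z_5=u_1-1$ we recover \eqref{pasring}.
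\end{remar}

\begin{cor}
Let $\rho=\sigma_i$ be absolutely irreducible, with $\rho\cong\rho(1)$, and take $S=\{\rho\}$. Let $q$ be the order of $\mu_{p^\infty}(F_i)$. Then the universal deformation ring of $\rho$ is the hypersurface
$$(1+X)^q=\prod_{a\in\Omega}(1+aa^*)^{1-\kappa^{l(a)}}$$
in a power series ring over $\OO$ in $nd^2+2$ variables, which include $X$ and the $a\in Q$.
\end{cor}
\begin{proof}
Here $m_i=1$ and all the matrices are scalars. In each of the four cases $r_i$ becomes $u^q$, where $u-1$ is a coordinate.
\end{proof}

For $F=\mathbb Q_2$ we may choose $\varphi$ with $\kappa=1$. So every absolutely irreducible $\rho$ has the deformation ring $\OO[\mu_2][[t_1,\dots,t_{d^2+1}]]$. For $F=\mathbb Q_3$ and $d=2$ we may take $\kappa=-1$, and the equation is $(1+X)^3=(1+aa^*)^2$; compare \cite{boe3}.

\section{Quadratic equations}\label{quadrics}

When $m_i>2$ the operator $\pr$ is an infinite iteration, though finitely many steps determine it to any given order. It can be avoided if every orbit has a member which does not occur in $\rho$. Write $h(\sigma,\tau)$ for the number \eqref{count}, so that $h(\sigma,\tau)=h(\tau,\sigma(1))$.

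\begin{thm}
Let $\rho=\bigoplus_{\sigma\in S_0}\sigma^{\oplus\nu_\sigma}$, where $S_0\subset S$ contains no full orbit. For $\sigma,\tau\in S_0$ and $1\le s\le h(\sigma,\tau)$ let $y_{\tau,\sigma}^{(s)}$ be a generic $\nu_\tau\times\nu_\sigma$ matrix. Then $R^{\ver}$ is the power series ring over $\OO$ in their entries modulo the equations
$$\sum_{\tau\in S_0}\sum_{s=1}^{h(\sigma,\tau)}y^{(s)}_{\sigma(1),\tau}\,y^{(s)}_{\tau,\sigma}=0\qquad(\sigma,\sigma(1)\in S_0).$$
The hypothesis on $S_0$ holds for the set of constituents of $\rho$ whenever $d<[F(\mu_p):F]$.
\end{thm}
\begin{proof}
A full orbit has total dimension $m_id_i\geq m_if_i\geq m$, which gives the last assertion.

Let $T_0$ be the quotient of $T$ by the $e_\sigma$ with $\sigma\notin S_0$. By Theorem \ref{versal} it suffices to find a change of variables in $T_0$ which brings the $z_\sigma$ to the stated form. By hypothesis there is a function $\hgt:S_0\to\ZZ$ with $\hgt(\sigma(1))=\hgt(\sigma)+1$ whenever both sides are defined. Filter $T_0$ by giving the arrows degree $1$ and $\varpi$ degree $2$. The leading term of $z_\sigma$ is its quadratic part, which is non-degenerate by Lemma \ref{minimal}. The partially defined injection $(\sigma,\tau)\mapsto(\tau,\sigma(1))$ raises the sum of the heights, so it has no cycles. Choosing dual bases along each of its chains, we arrange that
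$$z_\sigma\equiv z^0_\sigma:=\sum_yy'y$$
modulo degree $3$. Here $y$ runs over the arrows $y^{(s)}_{\tau,\sigma}$ leaving $\sigma$, and $y'=y^{(s)}_{\sigma(1),\tau}$.

Suppose that the congruence holds modulo degree $\ell\geq3$. The error in degree $\ell$ lies in the finite-dimensional $k$-vector space spanned by the monomials $hy$, where $y:\sigma\to\tau$ is an arrow and $h$ is a power of $\varpi$ times a path $\tau\to\sigma(1)$, of degree $\ell-1$. In degree $\ell$ the substitution $y'\mapsto y'+h$ adds $hy+\nu(hy)$ to $\sum_\sigma z^0_\sigma$, where $\nu(hy)=y''h$ if $\tau(1)\in S_0$, and $\nu(hy)=0$ otherwise. The operator $\nu$ raises by one the sum of the heights of the sources of the arrows in a monomial. So $\nu$ is nilpotent and $1+\nu$ is invertible. Hence the error can be removed by a substitution of degree $\ell-1$. These substitutions converge to the required change of variables.
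\end{proof}

\end{document}
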